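\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\EE}{\mathbf E}
\newcommand{\NN}{\mathbf N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\ja}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Multiplicative chaos for branching random walk in $\Z^4$]{Multiplicative chaos for the frequently visited points of critical branching random walk in $\Z^4$}
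\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the points of $\Z^4$ that are visited of order $\log^2N$ times by a critical branching random walk of spatial size $N$. For every subcritical thickness $a\in(0,4)$, we prove that their counting measure, divided by $N^{4-a}(\log N)^{a-1}$, converges in distribution. The limit is a new random measure, the multiplicative chaos of the four-dimensional Brownian snake. Up to a constant factor, it depends neither on the offspring distribution nor on the jump distribution.
\end{abstract}

\maketitle

\section{Introduction}

Consider a branching random walk in $\Z^4$ with offspring distribution $\mu$ and jump distribution $\theta$, started from one particle at the origin. Throughout, $\mu$ has mean one, variance $\sigma^2>0$ and a finite exponential moment. The distribution $\theta$ is symmetric, has covariance matrix $Q$, and its support is finite and generates $\Z^4$. Let $L(x)$ be the total number of particles that are ever located at $x$. The notation $f\preceq g$ means that $f\le Cg$ for a constant $C$, and $f\asymp g$ means that $f\preceq g\preceq f$.

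Four is the critical dimension for visiting points. We have
\begin{equation*}
P(L(x)>0)\asymp 1/(|x|^2\log|x|).
\end{equation*}
The lower bound was noted by Le Gall and Lin \cite{LL15}. The upper bound is due to Zhu \cite{Z15}, who later found the asymptotics \cite{Z17}. His argument is that a visited point typically receives of order $\log|x|$ visits. For the corresponding limit laws, see \cite{LM06,CL25}.

A walk with about $N^4$ particles has spatial size $N$ and visits about $N^4/\log N$ points \cite{LL16,Z17}, so some points receive far more visits than a typical one. The tail bounds of \cite{AHJ21,AS22} show that the relevant order is $\log^2N$. Berestycki, Hutchcroft and Jego \cite{BHJ23} studied these \emph{thick points}. For branching Brownian motion, with thickness measured by the number of particles that enter a unit ball before any of their ancestors, they proved that
\begin{equation}\label{known}
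\#\{\text{points of thickness }a\}=N^{4-a+o(1)},\qquad 0<a\le4.
\end{equation}
They also obtained versions of \eqref{known} for the occupation measure and for branching random walk, with the upper bound restricted to a smaller interval of $a$.

For a single planar random walk, the analogue of \eqref{known} is a theorem of Dembo, Peres, Rosen and Zeitouni \cite{DPRZ01}, and much more is known. The thick points of planar Brownian motion carry a natural measure, called Brownian multiplicative chaos \cite{BBK94,AHS20,J20}, which is the scaling limit of the thick points of the walk \cite{J23}. A main motivation of \cite{BHJ23} was the prospect of such a theory in four dimensions, and it is asked there (Section 1.1) whether one exists.

We construct the four-dimensional chaos in the whole subcritical phase, and prove that it is the scaling limit of the thick points of branching random walk. Let $\NN$ be the excursion measure of the Brownian snake in $\R^4$ started from $0$, and let $X$ be its occupation measure. We use the normalization of \cite{LG99}, so that $\NN(X(\R^4)\ge m)=(2\pi m)^{-1/2}$. Define
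\begin{equation*}
M_a^\eps(dz)=\eps^{-a}|\log\eps|^{1-a}\,1\Big\{X(B(z,\eps))\ge\frac a2\eps^4\log^2\eps\Big\}\,dz .
\end{equation*}
For the branching random walk, put $\kappa=\sigma^2/(4\pi^2\sqrt{\det Q})$ and
\begin{equation*}
X_N=\frac{4}{\sigma^2N^4}\sum_xL(x)\,\delta_{Q^{-1/2}x/N},\qquad
M_{a,N}=\frac{(\log N)^{1-a}}{N^{4-a}}\sum_{x:\,L(x)\ge a\kappa\log^2N}\delta_{Q^{-1/2}x/N}.
\end{equation*}
Finite measures are given the weak topology.

\begin{theorem}\label{main}
There is a constant $c_*=c_*(\mu,\theta)\in\R$ such that the following holds for every $a\in(0,4)$.
\begin{enumerate}
\item[(i)] As $\eps\to0$, $M_a^\eps$ converges to a finite measure $M_a$, in probability under $\NN(\,\cdot\mid X(\R^4)\ge m)$ for every $m>0$.
\item[(ii)] Condition the branching random walk to have at least $\sigma^2N^4/4$ particles in total. Then, as $N\to\infty$,
\begin{equation*}
(X_N,M_{a,N})\longrightarrow\big(X,\ \sqrt{\det Q}\;e^{ac_*}M_a\big)
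\end{equation*}
in distribution, where the limit is taken under $\NN(\,\cdot\mid X(\R^4)\ge1)$.
\item[(iii)] $\NN$-almost everywhere, $\supp M_a=\supp X$, and $M_a$ is carried by
\begin{equation*}
\mathcal T_a=\Big\{z:\ \lim_{\eps\to0}\frac{X(B(z,\eps))}{\eps^4\log^2\eps}=\frac a2\Big\}.
\end{equation*}
This set has Hausdorff dimension $4-a$, and $M_a$ gives no mass to sets of smaller dimension.
\end{enumerate}
The limits in (i) and (ii) are the same for $M^\eps_{a_\eps}$ and $M_{a_N,N}$, whenever $a_\eps\to a$ and $a_N\to a$.
\end{theorem}

\begin{remark}
In particular, the number of points visited at least $a\kappa\log^2N$ times, divided by $N^{4-a}(\log N)^{a-1}$, converges in distribution to a positive and finite random variable. The power of the logarithm depends on $a$, which does not happen for the planar walk \cite{J23}. Taking $a_N=a+h/\log N$, we see that raising the threshold by $h\kappa\log N$ multiplies the limit by $e^{-h}$.
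\end{remark}

\begin{remark}
For $a>4$, Lemma \ref{key_1}(a) below shows that $M_{a,N}=0$ with probability tending to one. We do not treat the critical value $a=4$.
\end{remark}

\section{Proof of the main theorem}

We first describe the method. As a function of the starting point, $\log Ee^{\lambda L(y)/\kappa}$ solves, up to a constant factor, a lattice version of $-\frac12\Delta v=v^2$ with a source at $y$. At distance $e^t$ from $y$ the solution is about $w(t)e^{-2t}$, where $w'\approx w^2+w^3$. Hence $w$ becomes of order one at distance $N$ when $1/\lambda\approx\log N+\log\log N$. For such $\lambda$, the solution far from $y$ is asymptotically the same whether the source is a point or a small ball. We construct the solutions for complex $\lambda$, which allows us to invert the Laplace transform with no loss. It follows that thick sites and thick balls have the same correlations. A truncated second moment then shows that they define the same measure.

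The use of the radial equation for thick points, and its double logarithmic correction, go back to \cite{BHJ23}. The truncated $L^2$ comparison follows Berestycki's treatment of Gaussian multiplicative chaos \cite{B17}. The inversion combines ideas from singularity analysis \cite{FO90} and from the Wiener--Ikehara theorem \cite{GV81}.

From now on we apply the map $Q^{-1/2}$. The walk then lives on the lattice $\Lambda=Q^{-1/2}\Z^4$, which has density $\sqrt{\det Q}$, and its jumps have identity covariance. Put $\omega=2\pi^2\sqrt{\det Q}$ and $\ja x=1+|x|$. We use three known facts.
\begin{enumerate}
\item[(F1)] The Green function of $\theta$ satisfies $G(x)=\omega^{-1}|x|^{-2}+O(|x|^{-4})$ (Theorem 4.3.1 in \cite{LL10}).
\item[(F2)] For $m>0$, we have $P(X_N(\R^4)\ge m)\asymp N^{-2}$. Conditionally on this event, $(X_N,\supp X_N)$ converges in distribution to $(X,\supp X)$ under $\NN(\,\cdot\mid X(\R^4)\ge m)$, with the Hausdorff metric for the supports. This is the convergence of discrete snakes (\cite{JM05}, see also \cite{LL15}), summed over the size of the tree.
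\item[(F3)] Under $\NN$, the measure $c^4X(\cdot/c)$ is distributed as $X$ under $c^2\NN$, and $\NN(\supp X\not\subset B(0,\delta))<\infty$. Given the path $\mathrm w$ of the snake at a fixed time, the subtrees that later branch off $\mathrm w$ form a Poisson process with intensity $2\,dt\,\NN_{\mathrm w(t)}$, where $\NN_z$ is the translate of $\NN$ by $z$ (Chapters IV and V of \cite{LG99}).
\end{enumerate}

Let $\rho_1=\omega1_{\{0\}}$. For $r>1$, let $\rho_r$ be the multiple of the indicator of $\{x\in\Lambda:|x|<r\}$ whose sum is $\omega$. Write
\begin{equation*}
L[\varphi]=\frac2{\sigma^2}\sum_xL(x)\varphi(x),\qquad \ell_r(y)=L[\rho_r(\cdot-y)],\qquad Z_s(y)=\ell_{Ne^{-s}}(y).
\end{equation*}
Then $\ell_1=L/\kappa$, and for fixed $\eps$, as $N\to\infty$,
\begin{equation}\label{ell}
\ell_{\eps N}(y)=(2+o(1))\,\eps^{-4}X_N(B(y/N,\eps)).
\end{equation}
In \eqref{cr} we will define a bounded family of constants $(c_r)_{r\ge1}$. As $r\to\infty$ it has a limit $c_\infty$, which does not depend on $\mu$ or $\theta$. A \emph{probe} consists of a radius $r\ge1$ and a level $\alpha>0$. To a probe we attach
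\begin{equation*}
T=\log(N/r),\qquad \tau=T+\log T-c_r,\qquad I(y)=\tau e^{\alpha\tau}\,1\{\ell_r(y)\ge\alpha\tau^2\}.
\end{equation*}
Primes refer to a second probe.

The theorem rests on two lemmas. In both, the walk is \emph{killed} outside $D=\{x\in\Lambda:|x|<N/4\}$, that is, particles outside $D$ are deleted together with their descendants. We write $\EE=N^2E$. All points $y,y',y_j$ lie in $\Lambda$ and have norm at most $N/8$. The levels lie in a fixed compact subset of $(0,\infty)$, on which constants may depend, and $T,T'$ are sufficiently large in terms of the fixed parameters.

\begin{lemma}\label{key_1}
(a) We have $\EE I(y)\preceq N^2\ja y^{-2}$. If $T\to\infty$, $\alpha\to a$ and $y/N$ has a nonzero limit, then $\EE I(y)$ has a positive limit.

(b) Suppose that $|y|,|y'|,|y-y'|\ge\delta N$. Then $\EE[I(y)I'(y')]\le C(\delta)$. Fix $s_1\in\N$, and let $\Phi$ be a bounded continuous function of $(Z_s(y),Z_s(y'))_{s=1,\dots,s_1}$. If $T,T'\to\infty$, $\alpha,\alpha'\to a$ and $(y/N,y'/N)$ converges, then $\EE[I(y)I'(y')\Phi]$ converges. The limit is the same for all such sequences of probes.
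\end{lemma}

\begin{lemma}\label{key_2}
Fix $\delta,\gamma\in(0,1)$, $k\in\{1,2\}$, $|\beta|\le1/2$ and $q\in\R$ with
\begin{equation*}
q+\frac k{1+\beta}<1 .
\end{equation*}
There are $C$ and $s_*$ with the following property. Let $s_*\le s\le\gamma T$ and $|y_j|\ge\delta N$ for $j\le k$. If $k=2$, assume that $e^{-s-1}N\le|y_1-y_2|\le e^{-s}N$. Then
\begin{equation}\label{mix}
\EE\Big[e^{qZ_s(y_1)/s}\prod_{j\le k}I(y_j)\Big]\le Ce^{k\alpha\beta s}.
\end{equation}
If $k=1$, this remains true with an extra factor $I'(y')$ inside the expectation, provided that $|y'|,|y'-y_1|\ge\delta N$.
\end{lemma}

These lemmas are proved in Section 3. We now deduce the theorem from them.

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: all probes give the same measure.} For the killed walk, put
\begin{equation*}
M=\frac1{\sqrt{\det Q}\,N^4}\sum_{|y|\le N/8}I(y)\,\delta_{y/N}.
\end{equation*}
Take two sequences of probes with $T,T'\to\infty$ and $\alpha,\alpha'\to a$. Let $f\ge0$ be continuous, with compact support in $\{0<|z|<1/8\}$. We claim that
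\begin{equation}\label{same}
N^2P(|M(f)-M'(f)|>u)\to0\qquad\text{for every }u>0.
\end{equation}

Fix $p\in(0,4-a)$. Choose $\gamma<1$ and $\eta\in(0,a/2)$ such that $a<\gamma(4-p)$ and $(1+\eta)(a+2\eta)<4-p$. Apply Lemma \ref{key_2} with $k=1$, $|\beta|$ small and $q=\beta-2\beta^2$, and use Markov's inequality. We take $\beta>0$ for upper deviations of $Z_s$ and $\beta<0$ for lower deviations. In both cases the resulting exponent is $(-|\beta|\eta+O(\beta^2)+o(1))s$. Therefore, for $y/N\in\supp f$,
\begin{equation}\label{dev}
\EE\big[I(y);\,|Z_s(y)-as^2|>\eta s^2\big]\preceq e^{-cs},\qquad s_*\le s\le\gamma T.
\end{equation}
The same bound holds with an extra factor $I'(y')$ if $|y'|,|y-y'|\ge\delta N$, with constants and $s_*$ depending on $\delta$.

Let $\chi:\R\to[0,1]$ be continuous, equal to $1$ on $[a-\eta,a+\eta]$ and to $0$ outside $[a-2\eta,a+2\eta]$. For a large integer $s_0$, set
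\begin{equation*}
J(y)=\prod_{s\in\N,\ s_0\le s\le\gamma T}\chi(Z_s(y)/s^2),
\end{equation*}
and define $\widetilde M$ like $M$, with $IJ$ in place of $I$. By \eqref{dev},
\begin{equation}\label{loss}
\EE[M(f)-\widetilde M(f)]\preceq e^{-cs_0}.
\end{equation}
Next we show that
\begin{equation}\label{energy}
\EE\iint\frac{f(z)f(z')}{(|z-z'|\vee e^{-\gamma T})^p}\,\widetilde M(dz)\widetilde M(dz')\le C(s_0).
\end{equation}
Pairs with $|z-z'|\ge e^{-s_0}$ are covered by Lemma \ref{key_1}(b). Suppose that $e^{-s-1}N\le|y-y'|\le e^{-s}N$ for an integer $s\in[s_0,\gamma T]$. Lemma \ref{key_2} with $k=2$, $\beta=0$ and $q=-1-\eta$ gives
\begin{equation*}
\EE[I(y)J(y)I(y')]\preceq e^{(1+\eta)(a+2\eta)s}.
\end{equation*}
These pairs contribute at most $Ce^{(p-4+(1+\eta)(a+2\eta))s}$, which is summable in $s$. For the remaining pairs, $|y-y'|\le e^{-\gamma T}N$. We use $I(y')\le\tau e^{\alpha\tau}$ and Lemma \ref{key_1}(a), and obtain the contribution $O(e^{-(4-p)\gamma T}\tau e^{\alpha\tau})=o(1)$. This proves \eqref{energy}.

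Now expand $\EE[(\widetilde M(f)-\widetilde M'(f))^2]$ as a sum over pairs $(y,y')$. By \eqref{energy}, and since the cross terms are negative, the pairs with $|y-y'|<\delta N$ contribute at most $2C(s_0)\delta^p$ once $T,T'$ are large. For the other pairs, we delete from $J$ and $J'$ the factors with $s>s_1$. By the two-point version of \eqref{dev}, the error is at most $C(\delta)e^{-cs_1}$ for large $s_1$. After this change, the four terms of the expansion have the same limit, by Lemma \ref{key_1}(b) and dominated convergence, so they cancel. Letting $s_1\to\infty$ and then $\delta\to0$, we get
\begin{equation*}
\EE[(\widetilde M(f)-\widetilde M'(f))^2]\to0 .
\end{equation*}
Since $s_0$ is arbitrary in \eqref{loss}, this proves \eqref{same}.

\emph{Step 2: removing the killing.} For the walk without killing, put
\begin{equation*}
\cM_{N,r,\alpha}=\frac{e^{\alpha c_r}(N/r)^\alpha\,T^{1-\alpha}}{\sqrt{\det Q}\,N^4}\sum_y1\{\ell_r(y)\ge\alpha T^2\}\,\delta_{y/N}.
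\end{equation*}
Fix $m>0$ and condition on $X_N(\R^4)\ge m$. By (F2), the conditional law is at most $CN^2P$, and for large $R$ the walk stays in $B(0,RN/10)$ with conditional probability close to one.

We use Step 1 at scale $RN$. At this scale $\tau$ becomes $\hat\tau=T+\log T+\log R-c_r+o(1)$, and we choose the level $\hat\alpha$ with $\hat\alpha\hat\tau^2=\alpha T^2$. Then $\hat\alpha\to a$ and
\begin{equation*}
\hat\tau e^{\hat\alpha\hat\tau}=(1+o(1))\,R^{-a}e^{\alpha c_r}(N/r)^\alpha\,T^{1-\alpha}.
\end{equation*}
So, when the walk stays in $B(0,RN/10)$, the measure $\cM_{N,r,\alpha}$ is $(1+o(1))R^{4+a}$ times the image of $M$ under $z\mapsto Rz$. By Lemma \ref{key_1}(a), its total mass is tight, and its mass in a small ball around $0$ is small. Together with \eqref{same}, this gives
\begin{equation}\label{same2}
\cM_{N,r,\alpha}(f)-\cM_{N,r',\alpha'}(f)\to0\quad\text{in probability},
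\end{equation}
for every $f\in C_c(\R^4)$, whenever $T,T'\to\infty$ and $\alpha,\alpha'\to a$.

\emph{Step 3: proof of (i) and (ii).} Along any sequence $N\to\infty$, we may assume by Skorokhod's theorem that the convergence in (F2) is almost sure. All the measures $\cM_{N,r,\alpha}$ are functions of $X_N$. Let $f\in C_c(\R^4)$ be nonnegative, and put $\alpha^\pm=a_\eps\pm|\log\eps|^{-2}$. For almost every $z$ we have $X(\partial B(z,\eps))=0$. Hence \eqref{ell} and Fatou's lemma give
\begin{align*}
\limsup_{N\to\infty}\cM_{N,\eps N,\alpha^+}(f)&\le(1+o_\eps(1))\,e^{ac_\infty}M^\eps_{a_\eps}(f),\\
\liminf_{N\to\infty}\cM_{N,\eps N,\alpha^-}(f)&\ge(1-o_\eps(1))\,e^{ac_\infty}M^\eps_{a_\eps}(f),
\end{align*}
where $o_\eps(1)$ is deterministic and tends to $0$ with $\eps$. By \eqref{same2} and tightness,
\begin{equation*}
\lim_{\eps\to0}\limsup_{N\to\infty}P\big(|\cM_{N,1,a_N}(f)-e^{ac_\infty}M^\eps_{a_\eps}(f)|>u\big)=0\qquad\text{for every }u>0.
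\end{equation*}
Thus $M^\eps_{a_\eps}(f)$ is Cauchy in probability, and $e^{-ac_\infty}\cM_{N,1,a_N}(f)$ has the same limit. This limit depends on neither $(a_\eps)$ nor $(a_N)$. Since the supports stay bounded, (i) and (ii) follow, with $c_*=c_\infty-c_1$. The last assertion of the theorem follows as well.

\emph{Step 4: the support.} Take $r=1$, $\alpha=aT^2/\tau^2$ and $f\ne0$ in Step 1. By Lemma \ref{key_1}(a), Fatou's lemma and \eqref{loss}, we can fix $s_0$ such that $\liminf\EE\widetilde M(f)>0$. By \eqref{energy}, $\EE[\widetilde M(f)^2]$ is bounded. If $\widetilde M(f)>0$, then $Z_{s_0}(y)\ge(a-2\eta)s_0^2$ for some $y$, so $X_N(\R^4)\ge m$ for some fixed $m>0$. Removing the killing only increases $M$. The Paley--Zygmund inequality under the conditional law, and Step 3, now show that $\NN(M_a\ne0)>0$.

Replacing $X$ by $c^4X(\cdot/c)$ and $\eps$ by $c\eps$ amounts to replacing $a$ by $a_\eps=a\log^2(c\eps)/\log^2\eps$. By Step 3, $M_a$ is then replaced by $c^{4+a}M_a(\cdot/c)$. So the event $\{M_a\ne0\}$ is scale invariant, and (F3) forces $\NN(M_a\ne0)=\infty$. Consequently,
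\begin{equation*}
\NN(M_a\ne0,\ \supp X\subset B(0,\delta))=\infty\qquad\text{for every }\delta>0.
\end{equation*}
Fix a sequence $\eps\to0$ along which (i) holds $\NN$-almost everywhere. Since $M_a^\eps$ is increasing in $X$, the measure $M_a$ dominates the chaos of each subtree in (F3). By the last display, subtrees with nonzero chaos accumulate at the tip of $\mathrm w$. Hence $X$-almost every point belongs to $\supp M_a$. The inclusion $\supp M_a\subset\supp X$ is clear.

\emph{Step 5: thickness and dimension.} It suffices to work on the event $A=\{X(\R^4)\ge m,\ \supp X\subset B(0,R/10)\}$. By Lemma \ref{key_1}(a), $M_a(\{0\})=0$. For $\eps=Re^{-s}$, let $O_s$ be the set of $z$ such that
\begin{equation*}
2\eps^{-4}X(B(z,\eps))>(a+\eta)s^2\quad\text{or}\quad 2\eps^{-4}X(\overline{B(z,\eps)})<(a-\eta)s^2 .
\end{equation*}
This is an open condition on $(X,z)$. So \eqref{dev} at scale $RN$ and Fatou's lemma give $\NN[M_a(O_s\cap\{|z|>\delta\});A]\preceq e^{-cs}$ for large $s$. We sum over $s\in\eta\N$, use monotonicity in the radius, and let $\eta,\delta\to0$. This shows that $M_a$ is carried by $\mathcal T_a$.

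By \eqref{energy}, any subsequential limit of $f\widetilde M$, taken jointly with $M$, has finite $p$-energy. It therefore gives no mass to sets of dimension less than $p$. By \eqref{loss} with $s_0\to\infty$, the same is true of $M_a$. Here $p<4-a$ is arbitrary.

Finally, let $\alpha<a(1-\eta)^4$. Lemma \ref{key_1}(a) with $r=\eps N$ gives, uniformly in $|z|\ge\delta$,
\begin{equation*}
\NN\big(X(B(z,\eps))>\tfrac\alpha2\eps^4\log^2\eps,\ A\big)\le\eps^{\alpha+o(1)}.
\end{equation*}
For all small $\eps$, a given point of $\mathcal T_a$ is within distance $\eta\eps$ of some $z\in\eta\eps\Z^4$ for which this event occurs. Counting such $z$ for $\eps=2^{-n}$ gives $\dim\mathcal T_a\le4-\alpha$. Letting $\eta\to0$ and $\alpha\to a$ completes the proof of (iii).
\end{proof}

\section{Proof of the key lemmas}

In this section, $P$ also denotes the operator $Pv(x)=\sum_e\theta(e)v(x+e)$. Put $\bar v(x)=\max_{e\in\supp\theta}|v(x+e)|$, and let $F$ be the generating function of $\mu$, which is analytic near $1$. For complex functions $v$ with $\bar v$ small, define
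\begin{equation*}
\Psi[v]=\frac{\sigma^2}2\log F\big(Pe^{2v/\sigma^2}\big)-Pv=\Psi_2[v]+O(\bar v^3),
\end{equation*}
where $\Psi_2[v]=(Pv)^2+\sigma^{-2}(P(v^2)-(Pv)^2)$. By analyticity,
\begin{equation}\label{lip}
|\Psi[v+u]-\Psi[v]|\preceq(\bar v+\bar u)\bar u,\qquad |\Psi[v+u]-\Psi[v]-\Psi[u]|\preceq\bar v\bar u .
\end{equation}
We call $v$ a \emph{solution in $A$ with source $\varphi$} if it is defined on $A^+=A\cup(A+\supp\theta)$ and
\begin{equation}\label{eq}
(1-P)v=\varphi+\Psi[v]\quad\text{on }A.
\end{equation}

Let $\cY$ be a set of one or two points of norm at most $N/8$, and put $U_p(x)=\sum_{y\in\cY}\ja{x-y}^{-p}$. By (F1),
\begin{equation}\label{hardy}
G*(U_1U_2)\preceq G*U_3\preceq U_1 .
\end{equation}
A solution in $D$ is called \emph{small} if it vanishes outside $D$ and $|v|<\eps_0U_2$, where $\eps_0$ is a sufficiently small constant. We write $G_D$ for the Green function of the random walk killed outside $D$.

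We need four propositions. The first identifies small solutions, and the next two construct them. The fourth inverts the Laplace transform.

\begin{prop}\label{small}
Each source has at most one small solution. The sources that have one form an open subset of $\C^D$, on which the solution is holomorphic. If such a source $\varphi$ is real, then the killed branching random walk started from $x$ satisfies $E_xe^{L[\varphi]}=e^{2v(x)/\sigma^2}$.
\end{prop}

\begin{proof}
A small solution satisfies $v=G_D(\varphi+\Psi[v])$. By \eqref{lip} and \eqref{hardy}, on the set $\{|v|<\eps_0U_2\}$ the map $v\mapsto G_D\Psi[v]$ has Lipschitz constant $O(\eps_0)$ for the norm $\max|v|/U_1$. This gives uniqueness. The implicit function theorem gives the second assertion.

If $\varphi$ is real, so is $v$, by uniqueness. The function $u=e^{2v/\sigma^2}$ satisfies $u=e^{2\varphi/\sigma^2}F(Pu)$ in $D$ and equals $1$ outside. Consider the killed branching process in which a particle at $x$ has children at $x_1,\dots,x_n$ with probability
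\begin{equation*}
\frac{\mu(n)}{F(Pu(x))}\prod_{i\le n}\theta(x_i-x)u(x_i).
\end{equation*}
On finite trees, its law has density $e^{L[\varphi]}/u(x)$ with respect to the original law. So we only need to check that it dies out. Its mean matrix is at most $(1+C\eps_0U_2)P_D$, where $P_D$ is the restriction of $P$ to $D$. The powers of this matrix add up to $\sum_n(G_D\,C\eps_0U_2P_D)^nG_D$, which is finite by \eqref{hardy}.
\end{proof}

\begin{prop}\label{sum}
Let $\cY=\cY_1\cup\cY_2$, where the two sets are at distance at least $\delta N$ and $\cY_2$ may be empty. For $i=1,2$, let $v_i$ be a solution in $D$ with source $\varphi_i$, such that $|v_i(x)|\le\eps\sum_{y\in\cY_i}\ja{x-y}^{-2}$. Let $|\varphi_0|\le\eps N^{-4}$. If $\eps\le\eps(\delta)$, then the source $\varphi_0+\varphi_1+\varphi_2$ has a small solution $v$, and
\begin{equation}\label{rem}
|v-v_1-v_2|\preceq\eps U_1/N.
\end{equation}
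Suppose also that $N\to\infty$ and $\cY/N$ converges. Assume that $N^2v_i(x)$ converges as $x/N\to z$, for every $z\notin\lim\cY/N$, and that $N^4\varphi_0(x)$ converges for almost every $z$. Then $N^2v(x)$ converges as $x/N\to z$, for every $z\notin\lim\cY/N$ with $|z|<1/4$. The limit is determined by the limits of the data.
\end{prop}

\begin{proof}
Let $\mathcal Hv$ be the function that is harmonic in $D$ and equals $v$ outside $D$. We look for $v=v_1+v_2+u$, where
\begin{equation*}
u=-\mathcal H(v_1+v_2)+G_D\big(\varphi_0+\Psi[v_1+v_2+u]-\Psi[v_1]-\Psi[v_2]\big).
\end{equation*}
On $D^+$ we have $N^{-2}\preceq U_1/N\preceq U_2$ and $\bar v_1\bar v_2\preceq\eps^2\delta^{-2}U_3/N$. By \eqref{lip} and \eqref{hardy}, at $u=0$ the right-hand side is $O((\eps+\eps^2\delta^{-2})U_1/N)$. On the ball $|u|\le C\eps U_1/N$, it has Lipschitz constant $O(\eps)$ for the norm $\max|u|/U_1$. So the iterates starting from $0$ converge geometrically, uniformly in $N$. This gives $v$ and \eqref{rem}.

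For the last part, it suffices to show that each iterate, multiplied by $N^2$, converges in the stated sense. By Donsker's theorem, $N^2\mathcal H(v_1+v_2)$ converges. Since $G_D(\cdot,x')=G(\cdot-x')-\mathcal HG(\cdot-x')$, the function $\sqrt{\det Q}\,N^2G_D$ converges off the diagonal to the Green function $\mathsf G$ of Brownian motion in $B(0,1/4)$. Wherever $N^2v$ converges, $N^4\Psi[v]$ converges to the square of the limit. The claim follows by induction. Indeed, the rescaled summands are bounded by $C|z-z'|^{-2}\sum_{y\in\cY}|z'-y/N|^{-3}$, so small neighbourhoods of the singularities contribute uniformly little.
\end{proof}

For $b,K\ge2$, define
\begin{equation*}
\Omega(b,K,\tau)=\{\xi\in\C:\ |\re\xi-b|<1+|\im\xi|/K,\ \ |\im\xi|<K\tau\}.
\end{equation*}
To a point $\xi$ of this domain we attach
\begin{equation*}
\lambda=\frac1\tau-\frac\xi{\tau^2},\qquad \xi^*=\frac1\lambda-\tau=\frac{\xi}{1-\xi/\tau}.
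\end{equation*}

\begin{prop}\label{one}
Let $K\ge2$, $b\ge b_0(K)$, $T\ge T_0(b,K)$ and $\xi\in\Omega(b,K,\tau)$. There is a solution $v$ in $\cB=\{x\in\Lambda:|x|<N/2\}$ with source $\lambda\rho_r$ such that, with $d=r+|x|$,
\begin{equation}\label{size}
|v(x)|\preceq\frac1{d^2\,(b+\log(N/d))}.
\end{equation}
For $2\le s\le T$, we have $|s+\xi^*|\succeq s$ and
\begin{equation}\label{flux}
\lambda+\frac1\omega\sum_{|x|<Ne^{-s}}\Psi[v](x)=\frac1{s+\xi^*}+O\Big(\frac{\log s}{s^2}\Big).
\end{equation}
If $\xi$ is real and fixed, $T\to\infty$ and $x/N\to z\ne0$, then $N^2v(x)\to\mathsf u_\xi(z)$. The limit does not depend on the sequence of radii, and
\begin{equation}\label{ulim}
|\mathsf u_\xi(z)|\asymp\frac1{|z|^2(\xi+\log(1/|z|))}.
\end{equation}
The implied constants may depend on $K$, but not on $b$ or $r$.
\end{prop}

\begin{proof}
\emph{Step 1: the radial equation.} The function $|x|^{-2}W(\log(N/|x|))$ solves $-\frac12\Delta v=v^2$ in $\R^4$ exactly when
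\begin{equation}\label{ode}
W''+2W'+2W^2=0 .
\end{equation}
Fix $\eta>0$, and let $\zeta\in\C$ have large modulus, with $|\arg\zeta|\le\pi-\eta$. Let $W$ solve \eqref{ode} with $W(0)=\zeta^{-1}$ and $W'(0)=-\zeta^{-2}-\zeta^{-3}$. The function $\Theta=(W'+W^2+W^3)/W^4$ satisfies $\Theta(0)=0$ and
\begin{equation*}
\Theta'=(-2+6W+7W^2-4\Theta W^3)\,\Theta-5-3W .
\end{equation*}
Thus $|\Theta|\le3$ as long as $|W|$ is small. During this time, $Y=1/W$ satisfies $Y'=1+1/Y+O(|Y|^{-2})$. The distance from $\zeta+s$ to the negative real axis is of order $|\zeta|+s$. By a continuity argument, $|Y(s)-\zeta-s|\preceq s/|\zeta|$ for all $s\ge0$. In particular, $Y$ avoids the negative real axis and $|Y(s)|\asymp|\zeta|+s$. Since $(Y-\log Y)'=1+O(|Y|^{-2})$, we get
\begin{equation}\label{Y}
\begin{gathered}
Y(s)-\log Y(s)=s+\Gamma(\zeta)+O\big((|\zeta|+s)^{-1}\big),\\
\Gamma(\zeta)=\zeta-\log\zeta+O(|\zeta|^{-1}),
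\end{gathered}
\end{equation}
where $\Gamma$ is holomorphic. We also have $W'=-W^2+O(|W|^3)$, $W''=O(|W|^3)$ and $W'''=O(|W|^3)$.

\emph{Step 2: a lattice solution for each $\zeta$.} In this step the strength of the source is not prescribed, but comes out of the construction. Let $g=G*\rho_r$ and $\nabla_eg(x)=g(x+e)-g(x)$, for $e\in\supp\theta$. By (F1), $g\preceq d^{-2}$ and $|\nabla_eg|\preceq d^{-3}$. Moreover, for $|x|\ge Cr$,
\begin{equation}\label{g}
g(x)=|x|^{-2}+O(rd^{-3}),\qquad \nabla_eg(x)=-2(e\cdot x)|x|^{-4}+O(rd^{-4}).
\end{equation}
Put
\begin{equation*}
t(x)=\tfrac12\log(1+|x|^2/r^2),\quad w(t)=W(T-t),\quad w_0=W(T),\quad V=g\cdot(w\circ t).
\end{equation*}
Then $|w_0|\preceq1/T$ and $|w(t)|\le|w_0|e^{t/4}\preceq|w_0|(d/r)^{1/4}$. We have the identity
\begin{equation}\label{leib}
(1-P)V=w(t)\rho_r-g\sum_e\theta(e)\nabla_e(w\circ t)-\sum_e\theta(e)\nabla_eg\,\nabla_e(w\circ t).
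\end{equation}
By Taylor's formula, the last two terms are $O(|w|^2d^{-4})$. For $|x|\ge Cr$, by \eqref{g} and \eqref{ode}, they add up to
\begin{equation*}
(w'-\tfrac12w'')|x|^{-4}+O(|w|^2rd^{-5})=w^2|x|^{-4}+O(|w|^2rd^{-5}).
\end{equation*}
The function $\Psi[V]$ has the same expansion. Hence the error $\cE=(1-P)V-\Psi[V]-w_0\rho_r$ satisfies
\begin{equation}\label{err}
|\cE|\preceq|w|^2rd^{-5}\preceq|w_0|^2r^{1/2}d^{-9/2}\quad\text{on }\cB.
\end{equation}

We now define
\begin{equation}\label{cr}
\cE_r=(1-P)(gt)-\Psi_2[g],\qquad c_r=\frac1\omega\sum_{x\in\Lambda}\cE_r(x).
\end{equation}
The computation above, with $w(t)$ replaced by $t$, gives $|\cE_r|\preceq rd^{-5}$. So $c_r$ is bounded. Suppose that $r\to\infty$ and $x/r\to z$. By (F1) and Riemann summation, $r^2g(x)\to\mathsf g(z)$ and $r^3\nabla_eg(x)\to e\cdot\nabla\mathsf g(z)$, where $\mathsf g(z)$ equals $2-|z|^2$ in the unit ball and $|z|^{-2}$ outside. By \eqref{leib} and dominated convergence,
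\begin{equation*}
c_r\to c_\infty=-\frac1{2\pi^2}\int_{\R^4}\Big(\tfrac14\Delta\big(\mathsf g(z)\log(1+|z|^2)\big)+\mathsf g(z)^2\Big)dz,
\end{equation*}
which does not depend on $\mu$ or $\theta$.

For bounded $t$, the function $w(t)-w_0-w_0^2t$ and its first two derivatives are $O(|w_0|^3)$. So for every fixed $A$, we have $\cE=w_0^2\cE_r+O_A(|w_0|^3r^{-4})$ on $\{|x|\le Ar\}$. Using \eqref{err} outside this set, we obtain
\begin{equation}\label{errsum}
\frac1\omega\sum_{x\in\cB}\cE(x)=(c_r+o(1))w_0^2\quad\text{as }T\to\infty,
\end{equation}
uniformly in $r$ and $\zeta$.

To remove the error, we use the operator $\mathcal Kf=G*f-\omega^{-1}(\sum_xf(x))\,g$. It has the property
\begin{equation*}
|f|\le r^{1/2}d^{-9/2}\quad\Longrightarrow\quad|\mathcal Kf|\preceq r^{1/2}d^{-5/2}.
\end{equation*}
Indeed, for $|x|\le Cr$ both terms are $O(r^{-2})$. For larger $x$, we use $|G(x-x')-g(x)/\omega|\preceq(r+|x'|)|x|^{-3}$ when $|x'|\le|x|/2$, and bound the two terms separately when $|x'|>|x|/2$.

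By \eqref{lip} and \eqref{err}, the map
\begin{equation*}
u\mapsto\mathcal K\big(1_{\cB}(\Psi[V+u]-\Psi[V]-\cE)\big)
\end{equation*}
therefore preserves the ball $|u|\le C|w_0|^2r^{1/2}d^{-5/2}$, and has Lipschitz constant $O(1/|\zeta|)$ for the corresponding weighted norm. Its fixed point $u$ is continuous in $\zeta$, and
\begin{equation}\label{cubic}
\sum_{\cB}|\Psi[V+u]-\Psi[V]|\preceq|w_0|^3\sum_xr^{1/4}d^{-17/4}\preceq|w_0|^3 .
\end{equation}
Applying $1-P$, we see that $v=V+u$ is a solution in $\cB$ with source $\lambda(\zeta)\rho_r$, where
\begin{equation*}
\lambda(\zeta)=w_0-\frac1\omega\sum_{\cB}(\Psi[V+u]-\Psi[V]-\cE)=w_0+(c_r+o(1))w_0^2 ,
\end{equation*}
by \eqref{errsum} and \eqref{cubic}. Hence $1/\lambda(\zeta)=Y(T)-c_r+o(1)$. By \eqref{Y} and the definition of $\tau$,
\begin{equation}\label{match}
\frac1{\lambda(\zeta)}-\tau=\Gamma(\zeta)+\log\frac{Y(T)}T+o(1).
\end{equation}

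\emph{Step 3: the choice of $\zeta$.} On $\Omega(b,K,\tau)$ we have $|1-\xi/\tau|\asymp1$. Therefore $b\preceq|\xi^*|\asymp|\xi|\preceq T$ and $|\im\xi^*|\asymp|\im\xi|$. If $|\im\xi|\ge b/2$, then $|\im\xi^*|\succeq|\xi^*|$. Otherwise $\re\xi^*>0$. So $|\arg\xi^*|\le\pi-2\eta$ for some $\eta=\eta(K)>0$, and $|s+\xi^*|\asymp s+|\xi^*|$.

For large $b$, Steps 1 and 2 thus apply to every $\zeta$ in the disc $|\zeta-\xi^*|\le|\xi^*|^{1/2}$. By \eqref{Y} and \eqref{match}, the continuous function $1/\lambda(\zeta)-\tau-\zeta$ is $O(\log|\xi^*|)$ on this disc. By Brouwer's theorem, there is $\zeta=\xi^*+O(\log|\xi^*|)$ with $1/\lambda(\zeta)-\tau=\xi^*$, that is, with $\lambda(\zeta)=\lambda$. We take the corresponding $v$. It satisfies \eqref{size}, because $|W(s)|\preceq1/(b+s)$.

By \eqref{cubic} and the expansion of $\Psi[V]$, the sum over $\cB$ of $|\Psi[v]-w(t)^2(r^2+|x|^2)^{-2}|$ is $O(|w_0|^2)$. Comparing a sum with an integral, we find that the left-hand side of \eqref{flux} equals
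\begin{equation*}
W(T)+\int_s^TW^2+O(s^{-2})=W(s)+O(s^{-2}).
\end{equation*}
Since $Y(s)=s+\xi^*+O(\log(s+|\xi^*|))$, this proves \eqref{flux}.

Finally, if $\xi$ is fixed and $T\to\infty$, then \eqref{match} gives $\Gamma(\zeta)\to\xi$. By Cauchy's estimate, $\Gamma'=1+O(1/|\zeta|)$, so $\Gamma$ is injective on the disc $|\zeta-\xi|\le|\xi|^{1/2}$. Hence $\zeta$ converges to a point that depends only on $\xi$. With the corresponding $W$, the limit of $N^2v$ is $\mathsf u_\xi(z)=|z|^{-2}W(\log(1/|z|))$, and \eqref{ulim} follows.
\end{proof}

Let $k\in\{1,2\}$, let $\tau_1,\dots,\tau_k$ be given, and let $\nu$ be a positive measure on $[0,\infty)^k$. We say that $\nu$ is \emph{$(b,K,A)$-regular} if its Laplace transform is finite on $(b-1,b+1)^k$ and equals there a constant plus a function $H$, where $H$ is holomorphic and bounded by $A$ on $\prod_j\Omega(b,K,\tau_j)$. For levels $\alpha_j$ in a fixed compact subset of $(0,\infty)$, put
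\begin{equation*}
\mathcal I=\int\prod_{j\le k}\tau_je^{-\tau_j(t_j-\alpha_j)}1\{t_j\ge\alpha_j\}\,\nu(dt).
\end{equation*}

\begin{prop}\label{invert}
(a) If $\nu$ is $(b,K,A)$-regular and $\tau_j\ge2b$ for all $j$, then $\mathcal I\le C(b,K)A$.

(b) Consider a sequence along which $\tau_j\to\infty$ and $\alpha_j\to a$. Suppose that for every $K\ge2$ there are $b$ and $A$ such that $\nu$ is eventually $(b,K,A)$-regular, and $H$ converges on $(b-1,b+1)^k$ to a function $H_\infty$. Then $\nu$ converges vaguely on $(0,\infty)^k$ to a measure with a continuous density $\mathsf f$, and $\mathcal I\to\mathsf f(a,\dots,a)$. For each $K$, the function $H_\infty$ determines $\mathsf f$, and
\begin{equation}\label{lap}
\partial_1^2\cdots\partial_k^2H_\infty(b,\dots,b)=\int\mathsf f(t)\prod_jt_j^2e^{-bt_j}\,dt .
\end{equation}
\end{prop}

\begin{proof}
Let $\nu_b(dt)=\prod_jt_j^2e^{-bt_j}\,\nu(dt)$. For $|h_j|\le K\tau_j/2$, its Fourier transform is
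\begin{equation*}
\hat\nu_b(h)=\int e^{-ih\cdot t}\,\nu_b(dt)=\partial_1^2\cdots\partial_k^2H(b+ih_1,\dots,b+ih_k),
\end{equation*}
by the identity theorem. Cauchy's estimate on discs of radii $(1+|h_j|)/(4K)$ gives $|\hat\nu_b(h)|\le C(K)A\prod_j(1+|h_j|)^{-2}$ for such $h$. Let $\chi_j$ be continuous integrable functions whose Fourier transforms vanish outside $[-K/2,K/2]$. Then
\begin{equation}\label{pars}
\int\prod_j\tau_j\chi_j(\tau_j(t_j-\alpha_j))\,\nu_b(dt)=\frac1{(2\pi)^k}\int\hat\nu_b(h)\prod_j\hat\chi_j(-h_j/\tau_j)e^{i\alpha_jh_j}\,dh .
\end{equation}
The quantity $\mathcal I$ is the left-hand side of \eqref{pars} with $\chi_j$ replaced by
\begin{equation*}
\psi_j(u)=(\alpha_j+u/\tau_j)^{-2}e^{b(\alpha_j+u/\tau_j)}\psi(u),\qquad\psi(u)=e^{-u}1\{u\ge0\}.
\end{equation*}
The function $\chi_0(u)=(1-\cos u)/u^2+(1+\cos u)/(u-\pi)^2$ is of order $(1+u^2)^{-1}$, and its Fourier transform vanishes outside $[-1,1]$. Since $\psi_j\le C(b)\chi_0$, part (a) follows from \eqref{pars}.

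In (b), Vitali's theorem shows that $\hat\nu_b$ converges pointwise to a continuous integrable function, which is determined by $H_\infty$. So $\nu_b$ converges weakly to a measure with a continuous density. This gives the vague convergence and \eqref{lap}. As a vague limit, $\mathsf f$ does not depend on $b$ or $K$. By dominated convergence, \eqref{pars} tends to $(a^2e^{-ab})^k\,\mathsf f(a,\dots,a)\prod_j\int\chi_j$.

We have $|\psi_j-a^{-2}e^{ab}\psi|\le o(1)\chi_0$, so we may replace $\psi_j$ by $a^{-2}e^{ab}\psi$. By \cite{GV81}, there are continuous integrable functions $\chi^-\le\psi\le\chi^+$ whose Fourier transforms vanish outside $[-K/2,K/2]$, with $\int(\chi^+-\chi^-)\to0$ as $K\to\infty$. For $k=2$, note that
\begin{equation*}
0\le\chi^+\otimes\chi^+-\psi\otimes\psi\le(\chi^+-\chi^-)\otimes\chi^++\chi^+\otimes(\chi^+-\chi^-).
\end{equation*}
Hence every limit point of $\mathcal I$ is within $C\,\mathsf f(a,\dots,a)\int(\chi^+-\chi^-)$ of $\mathsf f(a,\dots,a)$. We finish by letting $K\to\infty$.
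\end{proof}

We apply this as follows. Take $k\le2$ probes $(r_j,\alpha_j)$ at points $y_j$, and a real function $\varphi_0$. Write $\ell_j=\ell_{r_j}(y_j)$, and let
\begin{equation*}
\nu(\cdot)=\EE\Big[e^{L[\varphi_0]}\prod_je^{\ell_j/\tau_j};\ (\ell_j/\tau_j^2)_{j\le k}\in\cdot\ \Big].
\end{equation*}
Then
\begin{equation}\label{use}
\mathcal I=\EE\Big[e^{L[\varphi_0]}\prod_j\tau_je^{\alpha_j\tau_j}1\{\ell_j\ge\alpha_j\tau_j^2\}\Big].
\end{equation}
The Laplace transform of $\nu$ at $(\xi_j)$ is $\EE e^{L[\varphi]}$, where $\varphi=\varphi_0+\sum_j\lambda_j\rho_{r_j}(\cdot-y_j)$. Suppose that $\varphi$ has a small solution $v$ whenever $\xi_j\in\Omega(b,K,\tau_j)$ for all $j$. By Proposition \ref{small}, $\nu$ is then $(b,K,A)$-regular, with
\begin{equation}\label{H}
H=N^2\big(e^{2v(0)/\sigma^2}-1\big),\qquad A\preceq N^2\sum_j\ja{y_j}^{-2}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{key_1}]
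We begin with (b). Let $\varphi_0$ be a linear combination of the functions $\rho_{Ne^{-s}}(\cdot-y)$ and $\rho_{Ne^{-s}}(\cdot-y')$, $s=1,\dots,s_1$. We take fixed real coefficients, so small that $|\varphi_0|\le\eps(\delta)N^{-4}$. Given $K$, choose $b$ large. By \eqref{size}, Proposition \ref{sum} applies to the solutions of Proposition \ref{one} for the two probes, translated to $y$ and $y'$. So \eqref{H} holds, and Proposition \ref{invert}(a) with $\varphi_0=0$ gives the upper bound.

For fixed real $\xi_1,\xi_2$, Propositions \ref{one} and \ref{sum} also show that $H$ has a limit that does not depend on the probes. By Proposition \ref{invert}(b), the same is true of $\EE[I(y)I'(y')e^{L[\varphi_0]}]$. In other words, under the finite measure $\EE[I(y)I'(y');\,\cdot\,]$, the moment generating function of $(Z_s(y),Z_s(y'))_{s\le s_1}$ converges in a neighbourhood of the origin. This implies weak convergence and proves (b).

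The same argument, with one probe and $\varphi_0=0$, proves (a) except for the positivity of the limit. To prove positivity, let $y/N\to z_0$, and start the walk at a point $x$ with $x/N\to z\in B(0,1/4)\setminus\{z_0\}$. For large real $\xi$, let $\mathsf v_\xi(z)$ be the limit of $N^2v(x)$. By \eqref{size} and \eqref{rem}, used with $K=2$ and $b=\xi$,
\begin{equation}\label{near}
|\mathsf v_\xi(z)-\mathsf u_\xi(z-z_0)|\preceq\xi^{-1}|z-z_0|^{-1}.
\end{equation}
Let $\mathsf f_z$ be $\sigma^2/2$ times the density given by Proposition \ref{invert}(b). We must show that $\mathsf f_0(a)>0$. Since $\mathsf v_\xi(z)\to0$ as $\xi\to\infty$, integrating \eqref{lap} twice gives
\begin{equation*}
\mathsf v_\xi(z)=\int_0^\infty e^{-\xi t}\,\mathsf f_z(t)\,dt .
\end{equation*}

Next we pass to the limit in $v=G_D(\lambda\rho_r(\cdot-y)+\Psi[v])$. We have $\lambda\to0$. By \eqref{size} and \eqref{rem}, the sum of $|\Psi[v]|$ over $B(y,\delta N)$ is $O(1/|\log\delta|)$ for large $T$. Hence $\mathsf v_\xi(z)=\int\mathsf G(z,z')\mathsf v_\xi(z')^2dz'$. By uniqueness of Laplace transforms,
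\begin{equation}\label{conv}
\mathsf f_z(t)=\int\mathsf G(z,z')\,(\mathsf f_{z'}*\mathsf f_{z'})(t)\,dz'\qquad\text{for almost every }t>0.
\end{equation}

Since $\mathsf G>0$, the support $S$ of $\mathsf f_z(t)\,dt$ does not depend on $z$, and $S+S\subset S$. For $z$ close to $z_0$, \eqref{ulim} and \eqref{near} give $\liminf_{\xi\to\infty}\xi\,\mathsf v_\xi(z)>0$. So $S$ contains arbitrarily small positive numbers, and therefore $S=[0,\infty)$. Each $\mathsf f_{z'}$ is thus positive on a dense open set, and $\mathsf f_{z'}*\mathsf f_{z'}$ is positive on $(0,\infty)$. The left-hand side of \eqref{conv} is continuous in $t$, and the right-hand side is lower semicontinuous by Fatou's lemma. It follows that $\mathsf f_z(a)$ is at least the right-hand side at $t=a$, which is positive.
\end{proof}

\begin{proof}[Proof of Lemma \ref{key_2}]
We tune the sources to the scale $\tilde N=Ne^{\beta s}$ instead of $N$. Put
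\begin{equation*}
\tilde T=T+\beta s,\quad \tilde\tau=\tilde T+\log\tilde T-c_r,\quad \tilde s=(1+\beta)s,\quad r_s=Ne^{-s}=\tilde Ne^{-\tilde s}.
\end{equation*}
When $s_*$ is large, so are $\tilde T$, $r_s/r$ and $\tilde N/r_s$. For $j\le k$ and $\xi_j\in\Omega(b,K,\tilde\tau)$, let $v_j$ be the solution of Proposition \ref{one} at scale $\tilde N$, translated to $y_j$. Let $\cY=\{y_j:j\le k\}$ and
\begin{equation*}
\varphi=\frac qs\rho_{r_s}(\cdot-y_1)+\sum_{j\le k}\lambda_j\rho_r(\cdot-y_j).
\end{equation*}
We claim that, for a suitable $K$ and large $s_*$,
\begin{equation}\label{claim}
\text{there is a solution $v$ in $D$ with source $\varphi$ and $|v|\preceq U_2/s$.}
\end{equation}

By \eqref{flux}, the total strength of the sources at distance $r_s$ is approximately
\begin{equation*}
m=\frac qs+\sum_{j\le k}\frac1{\tilde s+\xi_j^*}=O(1/s).
\end{equation*}
Put $\vartheta=\tilde s/\tilde\tau$, so that $1-\vartheta\ge(1-\gamma)/2$, and put $z_j=(1-\vartheta)\xi_j/\tilde s$. Since $\re z_j\ge-|\im z_j|/K$, we have $|1+z_j|^{-1}\le1+1/K$. Therefore
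\begin{equation*}
\re\frac{\tilde s}{\tilde s+\xi_j^*}=\frac1{1-\vartheta}\Big(\re\frac1{1+z_j}-\vartheta\Big)\le1+\frac2{(1-\gamma)K}.
\end{equation*}
By the assumption on $q$, we can fix $K$ such that $\re(sm)\le1-c$ for some $c\in(0,1)$. Then the function $w(t)=m/(1-mt)$ satisfies $w'=w^2$ and $|w|\preceq1/s$ on $[0,s]$.

Let $\cB'=\{x:|x-y_1|<2r_s\}$, $d=|x-y_1|$ and $t=\log(d/r_s)$. Define
\begin{equation*}
f=1_{\cB'}\sum_j\Psi[v_j]+1_{D\setminus\cB'}\,w(t)^2d^{-4},\qquad V=G*(\varphi+f).
\end{equation*}
By \eqref{size} and \eqref{flux}, the sum of $\varphi+f$ over $\cB'$ is $\omega m+O(s^{-2}\log s)$, and the sum of $|\varphi|+|f|$ over $\cB'$ is $O(1/s)$. Also, $m+\int_0^tw^2=w(t)$. To estimate $V(x)$, we use $G(x-x')=\omega^{-1}d^{-2}+O(\ja{x'-y_1}d^{-3})$ for $|x'-y_1|\le d/2$. The other points $x'$ contribute $O(s^{-2}d^{-2})$ if $d\ge4r_s$. For $3r_s/2\le d\le4r_s$, we simply have $V=O(s^{-1}r_s^{-2})$. Altogether,
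\begin{equation}\label{V}
V(x)=d^{-2}\big(w(t)+O(s^{-2}\log s+s^{-1}r_s/d)\big),\qquad x\in D^+,\ d\ge3r_s/2 .
\end{equation}
In $\cB'$, we have $(1-P)(V-\sum_jv_j)=qs^{-1}\rho_{r_s}(\cdot-y_1)$. By \eqref{size}, \eqref{V} and the maximum principle, $V-\sum_jv_j=O(s^{-1}r_s^{-2})$ there. In particular, $|V|\preceq U_2/s$ on $D^+$. By \eqref{lip}, and since $|y_1-y_2|\succeq r_s$ when $k=2$, the error $\cE=1_D(\Psi[V]-f)$ satisfies
\begin{equation*}
|\cE|\preceq
\begin{cases}
s^{-2}r_s^{-2}U_2&\text{on }\cB',\\
(s^{-3}\log s+s^{-2}r_s/d)\,d^{-4}&\text{on }D\setminus\cB'.
\end{cases}
\end{equation*}

For a large constant $A$ and $s\ge2A$, consider the weight
\begin{equation*}
h(x)=\sum_{j\le k}\frac{(1+|x-y_j|/r_s)^{A/s}}{\ja{x-y_j}\,(r_s+|x-y_j|)} .
\end{equation*}
Summing over dyadic shells around the points $y_j$, we find that on $D^+$,
\begin{equation*}
G*|\cE|\preceq\frac{\log s}{s^2}\,h,\qquad G*\Big(\frac{U_2h}s\Big)\preceq\frac hA,\qquad h\preceq e^AU_2,
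\end{equation*}
with constants independent of $A$. In the second bound, the shells between $r_s$ and $d$ give a geometric series with ratio $2^{A/s}$, which produces the factor $s/A$. Fix $A$ large, and then $s_*$ large. By \eqref{lip}, the map
\begin{equation*}
u\mapsto G*\big(\cE+1_D(\Psi[V+u]-\Psi[V])\big)
\end{equation*}
is a contraction of the ball $|u|\le Cs^{-2}(\log s)\,h$. If $u$ is its fixed point, then $v=V+u$ satisfies \eqref{claim}.

Proposition \ref{sum} now gives a small solution with source $\varphi$. If the second probe is present, we take $b$ large in terms of $\delta$, and add its solution from Proposition \ref{one}, at scale $N$, with $\cY_2=\{y'\}$. We apply \eqref{use}, \eqref{H} and Proposition \ref{invert}(a), with $\tilde\tau$ in place of $\tau$ and the level $\alpha\tau^2/\tilde\tau^2\asymp1$. This gives
\begin{equation*}
\EE\Big[e^{qZ_s(y_1)/s}\prod_{j\le k}\tilde\tau e^{\alpha\tau^2/\tilde\tau}\,1\{\ell_r(y_j)\ge\alpha\tau^2\}\Big]\le C,
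\end{equation*}
with or without the factor $I'(y')$. Finally, $\tilde\tau\asymp\tau$ and
\begin{equation*}
\alpha\tau-\alpha\tau^2/\tilde\tau\le\alpha(\tilde\tau-\tau)=\alpha\beta s+O(1).
\end{equation*}
This proves \eqref{mix}.
\end{proof}

\end{document}
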